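\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{property}{Property}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Deterministic, Fully Polynomial List Decoder for Folded Reed--Solomon Codes up to Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study list decoding of folded Reed--Solomon codes of length $n$ and rate $R$ from a fraction $1-R-\eps$ of adversarial errors. It was recently established that the list contains only $O(1/\eps)$ messages. However, the known decoders that find this list are either randomized or have a complexity that grows faster than any polynomial in $1/\eps$. We give a deterministic decoder whose complexity is near-linear in $n$ and polynomial in $1/\eps$. The decoder arranges copies of a base-field code in a banded matrix and couples them through an element of an extension field. A few elimination passes over the received word then produce one univariate polynomial, of degree at most $2/\eps$, that has the entire list among its roots.
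\end{abstract}

\section{Introduction}

Many communication and storage systems must tolerate errors that follow no statistical model. A code of rate $R$ can correct at most a fraction of about $(1-R)/2$ of such errors if its decoder has to name a single message. A list decoder may instead return a few candidates. Over large alphabets this doubles the tolerable fraction of errors to $1-R-\eps$, where $\eps>0$ is the gap to capacity.

The cost of approaching this limit depends on both the length $n$ and the gap $\eps$. A decoder whose complexity is exponential in $1/\eps$ stops being efficient once the gap falls well below $1/\log n$. One therefore wants a \emph{fully polynomial} decoder, whose complexity is polynomial in $n$ and in $1/\eps$. Since the code guarantees recovery from every admissible error pattern, one also wants a deterministic decoder, which never misses the transmitted message.

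The first explicit codes to achieve list decoding capacity were the folded Reed--Solomon (FRS) codes of Guruswami and Rudra \cite{GR08}. Guruswami and Wang \cite{GW13} showed that linear algebra confines the list to an affine space of dimension $O(1/\eps)$. The remaining task of finding the list inside this space is called \emph{pruning}. Exhaustive pruning takes time $(n/\eps)^{O(1/\eps)}$.

Kopparty et al.\ \cite{KRSW23} gave a randomized pruning procedure and bounded the list size by a function of $\eps$ alone. Goyal et al.\ \cite{GHKS24} computed the affine space in near-linear time. The bound on the list size was reduced to $O(1/\eps^2)$ by Srivastava \cite{Sri25} and to the optimal $O(1/\eps)$ by Chen and Zhang \cite{CZ25}. These two bounds are combinatorial, and do not by themselves give a faster decoder.

The work closest to ours is that of Ashvinkumar, Habib and Srivastava \cite{AHS26}, who gave two decoders that are near-linear in $n$. One is deterministic, but is not polynomial in $1/\eps$. The other is polynomial in $1/\eps$, but is randomized. We refer to \cite{KR26} for a survey of the area. More recently, deterministic decoding up to capacity was achieved for unfolded Reed--Solomon codes over prime fields \cite{BCPZZ26,Jer26}, with the gap treated as a fixed constant. To our knowledge, no deterministic fully polynomial list decoder was known for any code achieving capacity in the Hamming metric. In this paper we give such a decoder for FRS codes, and its complexity is also near-linear in $n$. Table~\ref{tab:compare} summarizes the comparison.

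\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Decoder & Deterministic & Complexity \\ \hline
\cite{GW13} & yes & $(n/\eps)^{O(1/\eps)}$ \\
\cite{KRSW23,GHKS24} & no & $2^{\mathrm{poly}(1/\eps)}\,\tilde O(n)$ \\
\cite{AHS26} & yes & $C(\eps)\,\tilde O(n)$, with $C$ superpolynomial in $1/\eps$ \\
\cite{AHS26} & no & $\mathrm{poly}(1/\eps)\,\tilde O(n)$ \\
Theorem~\ref{thm:main} & yes & $\tilde O(n/\eps^{10})$ \\ \hline
\end{tabular}
\caption{List decoders for FRS codes with folding $\Theta(1/\eps^2)$ over a field of size $O(n/\eps^2)$.}
\label{tab:compare}
\end{table}

Our construction resembles one that Domanovitz, Fong and Khisti \cite{DFK19} used to make rate-optimal streaming codes explicit. They bring a code over a base field to a banded form and insert an element $\alpha$ of an extension field in a few entries. The band allows symbols to be handled one after another, and $\alpha$ cannot be cancelled by base-field quantities. We use a similar combination inside a decoder and leave the code unchanged. The band lets us append the powers of one linear function of the message without weakening the code. The element $\alpha$ makes this single function determine the whole message.

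Two other parts of the decoder have precedents. Our elimination passes attach counters to basis vectors, in the manner of the frequent-element algorithm of Misra and Gries \cite{MG82} and the degree bookkeeping of Beckermann and Labahn \cite{BL94}. The idea of using the received word to avoid general polynomial factorization appears in the work of Chatterjee, Harsha and Kumar \cite{CHK25} on Reed--Solomon codes.

The remainder of this section fixes notation, recalls two known facts about FRS codes and states the results. Section~\ref{sec:construction} constructs the pruning procedure and works through an example. Section~\ref{sec:proofPrune} proves that the procedure is correct and bounds its complexity. Section~\ref{sec:proofMain} applies it to FRS codes. The appendices prove the two known facts in the form in which we use them.

\subsection{Notation}

We write $\F=\F_q$ and $[n]=\{1,\ldots,n\}$. Vectors are row vectors unless stated otherwise, and the superscript $t$ denotes transposition. The space of polynomials over $\F$ of degree less than $k$ is $\F[x]_{<k}$. The notation $\tilde O(N)$ stands for $N(\log N)^{O(1)}$.

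Complexity is measured in arithmetic operations in $\F$ and operations on integer counters and indices. We use the fact that two polynomials of degree at most $N$ can be multiplied, and one such polynomial can be evaluated at $N$ points, deterministically in $\tilde O(N)$ operations \cite{GG13}.

\subsection{Folded Reed--Solomon Codes}

\begin{definition}[\cite{GR08}]
Let $1\le k\le ns$, and let $\gamma\in\F$ have multiplicative order at least $ns$. The $(n,k,s)_{\F}$-FRS code maps a message $f\in\F[x]_{<k}$ to the $n$ symbols
\begin{equation}
\pi_i(f)=\left(f(\gamma^{(i-1)s}),f(\gamma^{(i-1)s+1}),\ldots,f(\gamma^{is-1})\right)\in\F^s,\qquad i\in[n].
\end{equation}
Its rate is $R=k/(ns)$.
\end{definition}

\subsection{Channel Model}

The channel replaces some of the $n$ symbols by arbitrary elements of $\F^s$. The positions and values of the errors are unknown to the decoder.

\begin{definition}
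For a received word $\mb r=(\mb r_1,\ldots,\mb r_n)\in(\F^s)^n$ and an integer $\tau\ge1$, the list $\mc L(\mb r,\tau)$ is the set of messages $f$ such that $\pi_i(f)=\mb r_i$ for at least $\tau$ indices $i$.
\end{definition}

List decoding from a fraction $1-R-\eps$ of errors means computing $\mc L(\mb r,\tau)$ for $\tau=\lceil(R+\eps)n\rceil$.

\subsection{From List Decoding to Pruning}

The first known fact confines the list to a small affine space. It is due to \cite{GW13}, and the near-linear complexity is due to \cite{GHKS24}.

\begin{lemma}[\cite{GW13,GHKS24}]
\label{lem:affine}
Let $1\le m\le s$ and
\begin{equation}
\tau\ge\frac{k}{s-m+1}+\frac nm.
\label{eq:tau}
\end{equation}
There is a deterministic algorithm that uses $\tilde O(m^3ns)$ operations and either reports correctly that $\mc L(\mb r,\tau)$ is empty, or outputs $f_0,f_1,\ldots,f_w\in\F[x]_{<k}$ such that $w<m$, the polynomials $f_1,\ldots,f_w$ are linearly independent, and
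\[
\mc L(\mb r,\tau)\subseteq f_0+\mathrm{span}(f_1,\ldots,f_w).
\]
\end{lemma}

The second fact is that the kernels of the maps $\pi_i$ form a subspace design.

\begin{lemma}[Guruswami and Kopparty \cite{GK16}]
\label{lem:design}
Let $1\le m\le s$. Every subspace $\mc W\subseteq\F[x]_{<k}$ of dimension at most $m$ satisfies
\[
\sum_{i=1}^n\dim(\mc W\cap\ker\pi_i)\le\frac{k}{s-m+1}\dim\mc W.
\]
\end{lemma}

Proofs are included in Appendices~\ref{app:affine} and~\ref{app:design}. Once coordinates are chosen on the affine space, the two lemmas leave the following problem.

\begin{definition}
\label{def:instance}
Let $w\ge1$ and $0\le\kappa<\tau\le n$, where $\kappa$ is real and $\tau$ is an integer. An $(n,w,\kappa,\tau)_{\F}$-pruning instance consists of matrices $\mb G_i\in\F^{w\times s}$ and vectors $\mb y_i\in\F^s$, $i\in[n]$, such that the kernels $\mc K_i=\{\mb u\in\F^w:\mb u\mb G_i=\mb 0\}$ satisfy
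\begin{equation}
\sum_{i=1}^n\dim(\mc W\cap\mc K_i)\le\kappa\dim\mc W\qquad\text{for every subspace }\mc W\subseteq\F^w.
\label{eq:design}
\end{equation}
A vector $\mb u\in\F^w$ \emph{agrees at position $i$} if $\mb u\mb G_i=\mb y_i$. The list $\mc L$ of the instance is the set of vectors that agree at $\tau$ or more positions.
\end{definition}

\subsection{Main Result}

\begin{theorem}
\label{thm:main}
Let $0<\eps<1$. Fix an $(n,k,s)_{\F}$-FRS code of rate $R$ with $s\ge6/\eps^2$, and an irreducible polynomial of degree $\lceil2/\eps\rceil$ over $\F$. There is a deterministic decoder that, for every received word, outputs all messages whose codewords agree with it in at least $(R+\eps)n$ positions. There are at most $2/\eps$ such messages, and the number of operations is
\begin{equation}
\tilde O\!\left(\frac{ns}{\eps^3}\right)+O\!\left(\frac{n}{\eps^{10}}+\frac{\log q}{\eps^5}\right).
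\label{eq:cost}
\end{equation}
\end{theorem}

The hidden constants are absolute, so $\eps$ may depend on $n$. Like $\gamma$, the irreducible polynomial does not depend on the received word. It can be found deterministically in time $\sqrt p\cdot\mathrm{poly}(1/\eps,\log q)$, where $p$ is the characteristic \cite{Sho90}. For the usual choice $s=\lceil6/\eps^2\rceil$ and $q=O(ns)$, decoding takes $\tilde O(n/\eps^{10})$ operations, and the total time including this preparation is $\mathrm{poly}(1/\eps)\,\tilde O(n)$.

Theorem~\ref{thm:main} is derived from the following statement, which uses nothing about the code except \eqref{eq:design} and holds over every finite field.

\begin{theorem}
\label{thm:prune}
Suppose we are given an $(n,w,\kappa,\tau)_{\F}$-pruning instance and an irreducible polynomial of degree $m\ge w$ over $\F$. Let
\begin{equation}
L=\left\lfloor\frac{n-\kappa}{\tau-\kappa}\right\rfloor.
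\label{eq:L}
\end{equation}
Then $|\mc L|\le L$, and $\mc L$ can be computed deterministically in $O(nsm^2+nm^6L^4+m^3L^2\log q)$ operations.
\end{theorem}

The bound $|\mc L|\le L$ is that of Chen and Zhang \cite{CZ25}. We obtain it again in the course of the proof. Our contribution is the algorithm.

\section{Explicit Construction of the Pruning Procedure}
\label{sec:construction}

We first record what we need from the extension field, and then describe the procedure in four steps. Throughout this section and the next we fix an instance as in Theorem~\ref{thm:prune}. Since $\tau\le n$, we have $L\ge1$.

\subsection{The Extension Field}

Let $\alpha$ be a root of the given irreducible polynomial and let $\E=\F(\alpha)=\F_{q^m}$. Define the column vector
\begin{equation}
\mb a=(1,\alpha,\ldots,\alpha^{w-1})^t.
\end{equation}
We call $\mb u\mb a\in\E$ the \emph{label} of $\mb u\in\F^w$. The elements $1,\alpha,\ldots,\alpha^{m-1}$ are linearly independent over $\F$, which gives the following two properties.

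\begin{property}
\label{prop:label}
Distinct vectors of $\F^w$ have distinct labels.
\end{property}

\begin{property}
\label{prop:split}
Write $\mb v\in\E^w$ as $\mb v=\sum_{e=0}^{m-1}\alpha^e\mb v^{(e)}$ with $\mb v^{(e)}\in\F^w$. If $\mb v\mb G_i=\mb 0$, then $\mb v^{(e)}\in\mc K_i$ for every $e$.
\end{property}

\subsection{The Procedure}
\label{sec:procedure}

\begin{enumerate}
\item \textbf{Forming the banded matrices.} Let $d=1+wL$. For each $i\in[n]$, define the $d\times sL$ matrix over $\E$
\begin{equation}
\mb H_i=\begin{bmatrix}
-\mb y_i & & & \\
\mb G_i & -\mb a\mb y_i & & \\
 & \mb G_i & \ddots & \\
 & & \ddots & -\mb a\mb y_i\\
 & & & \mb G_i
\end{bmatrix},
\label{eq:H}
\end{equation}
where blank entries are zero. It contains $L$ copies of the base-field matrix $\mb G_i$, and $\alpha$ occurs only in the blocks that couple consecutive copies. Let
\[
\mc J_i=\{\mb z\in\E^d:\mb z\mb H_i=\mb 0\}.
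\]
We write a vector of $\E^d$ as $\mb z=(b,\mb v_1,\ldots,\mb v_L)$, with $b\in\E$ and $\mb v_j\in\E^w$, and define $L+1$ linear forms
\begin{equation}
b_0(\mb z)=b,\qquad b_j(\mb z)=\mb v_j\mb a\quad(1\le j\le L).
\end{equation}
Then $\mb z\in\mc J_i$ if and only if
\begin{equation}
\mb v_j\mb G_i=b_{j-1}(\mb z)\,\mb y_i\qquad\text{for all }1\le j\le L.
\label{eq:band}
\end{equation}

\item \textbf{Elimination passes.} Start with $\mc U=\E^d$. A \emph{pass} takes a basis $\mb z_1,\ldots,\mb z_h$ of $\mc U$, attaches a counter $c_r=0$ to each $\mb z_r$, and does the following for $i=1,\ldots,n$.
\begin{enumerate}
\item[(a)] Reorder the basis vectors, together with their counters, so that $c_1\ge\cdots\ge c_h$.
\item[(b)] Form the rows $\mb z_1\mb H_i,\ldots,\mb z_h\mb H_i$. Apply Gaussian elimination from top to bottom, subtracting from a row only multiples of rows above it, until the nonzero rows are linearly independent. Apply the same operations to $\mb z_1,\ldots,\mb z_h$.
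\item[(c)] Add one to $c_r$ for every $r$ such that now $\mb z_r\mb H_i=\mb 0$.
\end{enumerate}
At the end of the pass, discard the basis vectors whose counters are below $\tau$, and let $\mc U$ be the span of the others. Repeat until a pass discards nothing. If $\mc U$ becomes $\{\mb 0\}$, output the empty list and stop.

\item \textbf{Forming a polynomial.} Find $p_0,\ldots,p_L\in\E$, not all zero, such that
\begin{equation}
\sum_{j=0}^Lp_j\,b_j(\mb z)=0\qquad\text{for all }\mb z\in\mc U,
\label{eq:relation}
\end{equation}
and set $P(X)=\sum_{j=0}^Lp_jX^j$. We show in Section~\ref{sec:proofPrune} that such coefficients exist. If $P$ is constant, output the empty list and stop.

\item \textbf{Reading off the list.} Call $\mb u\in\F^w$ a \emph{candidate} if $P(\mb u\mb a)=0$. Compute
\begin{equation}
P_0(X)=\prod_{\mb u\text{ candidate}}(X-\mb u\mb a),\qquad
P_i(X)=\prod_{\substack{\mb u\text{ candidate}\\ \mb u\mb G_i=\mb y_i}}(X-\mb u\mb a)\quad(i\in[n]).
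\label{eq:Pi}
\end{equation}
Section~\ref{sec:complexity} obtains these as greatest common divisors, without finding any roots. Maintain a factorization of $P_0$ in which every factor has a counter, starting from the single factor $P_0$ with counter zero. For $i=1,\ldots,n$, replace each factor $A$ having counter $c$ by the monic polynomial $\gcd(A,P_i)$ with counter $c+1$ and $A/\gcd(A,P_i)$ with counter $c$. Drop constant factors. At the end, for every linear factor $X-\mb u\mb a$ whose counter is at least $\tau$, output $\mb u$.
\end{enumerate}

The matrices in \eqref{eq:H} have two properties on which the procedure rests. For $\mb u\in\F^w$ with label $\theta=\mb u\mb a$, define its \emph{lift}
\begin{equation}
\hat{\mb u}=(1,\mb u,\theta\mb u,\ldots,\theta^{L-1}\mb u)\in\E^d.
\end{equation}

\begin{property}
\label{prop:lift}
We have $b_j(\hat{\mb u})=\theta^j$ for $0\le j\le L$. Moreover, $\hat{\mb u}\in\mc J_i$ if and only if $\mb u$ agrees at position $i$.
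\end{property}
\begin{proof}
We have $b_0(\hat{\mb u})=1$, and $b_j(\hat{\mb u})=\theta^{j-1}\mb u\mb a=\theta^j$ for $j\ge1$. Hence the $j$-th equation of \eqref{eq:band} reads $\theta^{j-1}(\mb u\mb G_i-\mb y_i)=\mb 0$.
\end{proof}

The second property says that \eqref{eq:design} survives the lifting with the same $\kappa$, however long the band is.

\begin{property}
\label{prop:banddesign}
Every $\E$-subspace $\mc U\subseteq\E^d$ of dimension $h\ge1$ satisfies
\begin{equation}
\sum_{i=1}^n\dim_{\E}(\mc U\cap\mc J_i)\le\kappa(h-1)+n.
\label{eq:banddesign}
\end{equation}
\end{property}
\begin{proof}
Let $\mc V=\{\mb z\in\mc U:b_0(\mb z)=0\}$. We first show that
\begin{equation}
\sum_{i=1}^n\dim_{\E}(\mc V\cap\mc J_i)\le\kappa\dim_{\E}\mc V.
\label{eq:V}
\end{equation}
Regard $\mc V$ as a vector space over $\F$. A vector in $\mc V$ is determined by its $mL$ components $\mb v_j^{(e)}\in\F^w$, where $1\le j\le L$ and $0\le e<m$. Number the components $1,\ldots,mL$ in lexicographic order of $(j,e)$. Let $\mc V_l$ be the $\F$-subspace of $\mc V$ on which the first $l-1$ components vanish, so that $\mc V_1=\mc V$ and $\mc V_{mL+1}=\{\mb 0\}$. Let $\mc W_l\subseteq\F^w$ be the image of $\mc V_l$ under the map that takes the $l$-th component. The kernel of this map is $\mc V_{l+1}$, and therefore
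\begin{equation}
\dim_{\F}\mc V=\sum_{l=1}^{mL}\dim_{\F}\mc W_l.
\label{eq:filtration}
\end{equation}

Take $\mb z\in\mc V_l\cap\mc J_i$, where $l$ is the number of the pair $(j,e)$. Then $b=0$ and $\mb v_1=\cdots=\mb v_{j-1}=\mb 0$, so $b_{j-1}(\mb z)=0$. The coupling term in the $j$-th equation of \eqref{eq:band} thus disappears, leaving $\mb v_j\mb G_i=\mb 0$. By Property~\ref{prop:split}, the $l$-th component of $\mb z$ lies in $\mc K_i$. Consequently, taking the $l$-th component maps $\mc V_l\cap\mc J_i$ into $\mc W_l\cap\mc K_i$, with kernel $\mc V_{l+1}\cap\mc J_i$. This gives
\[
\dim_{\F}(\mc V\cap\mc J_i)\le\sum_{l=1}^{mL}\dim_{\F}(\mc W_l\cap\mc K_i).
\]
Sum over $i$, apply \eqref{eq:design} to each $\mc W_l$, and use \eqref{eq:filtration}. The result is $\sum_i\dim_{\F}(\mc V\cap\mc J_i)\le\kappa\dim_{\F}\mc V$. Since $\mc V$ and $\mc V\cap\mc J_i$ are $\E$-spaces, dividing by $m$ yields \eqref{eq:V}.

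If $\mc V=\mc U$, then \eqref{eq:banddesign} follows from \eqref{eq:V} and $\kappa\le n$. Otherwise $\dim_{\E}\mc V=h-1$, and $\dim_{\E}(\mc U\cap\mc J_i)\le\dim_{\E}(\mc V\cap\mc J_i)+1$ for every $i$. Summing over $i$ again gives \eqref{eq:banddesign}.
\end{proof}

\begin{remark}
The procedure reads the pairs $(\mb G_i,\mb y_i)$ only in sequential order, $O(mL)$ times in all. Apart from the current pair, it stores $\mathrm{poly}(m,L)$ field elements and counters, however large $n$ is.
\end{remark}

\subsection{Example}

Let $\F=\F_3$ and $\E=\F_3(\alpha)$ with $\alpha^2=-1$. Take $n=4$, $w=2$ and $s=1$, and let the four equations $\mb u\mb G_i=\mb y_i$ be
\[
u_2=1,\qquad u_2=1,\qquad u_1=1,\qquad u_1+u_2=0.
\]
Each kernel $\mc K_i$ is a line, and no line occurs more than twice, so \eqref{eq:design} holds with $\kappa=2$. For $\tau=3$ we get $L=2$ and $d=5$. The list consists of $\mb u=(1,1)$ and $\mb u'=(2,1)$, with labels $1+\alpha$ and $2+\alpha$. For instance,
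\[
\mb H_3=\begin{bmatrix}-1&0\\1&-1\\0&-\alpha\\0&1\\0&0\end{bmatrix}.
\]
Every $\mc J_i$ has dimension three, so each position of the first pass increments three counters. That pass runs as follows.
\begin{itemize}
\item After positions $1$ and $2$, the sorted counters are $(2,2,2,0,0)$, and the first three basis vectors span $\mc J_1=\mc J_2$.
\item The space $\mc J_1\cap\mc J_3$ is spanned by $\hat{\mb u}$. At position $3$, exactly one of the first three rows therefore becomes zero, and so do the last two. The sorted counters are $(3,2,2,1,1)$.
\item The space $\mc J_1\cap\mc J_4$ is spanned by $\hat{\mb u}'$. After position $4$, the sorted counters are $(3,3,2,2,2)$.
\end{itemize}
Three vectors are discarded, leaving $\mc U=\mathrm{span}(\hat{\mb u},\hat{\mb u}')$. The second pass ends with counters $(3,3)$ and discards nothing. On $\mc U$ we have $b_2+\alpha b_1+b_0=0$, so
\[
P(X)=X^2+\alpha X+1=(X-1-\alpha)(X-2-\alpha).
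\]
In Step 4, $P_0=P_1=P_2=P$, while $P_3=X-1-\alpha$ and $P_4=X-2-\alpha$. Position $3$ splits $P$, and both linear factors end with counter $3$.

\section{Proof of Theorem~\ref{thm:prune}}
\label{sec:proofPrune}

We first analyze a single pass, then show that the procedure outputs exactly $\mc L$, and finally count operations. In this section all dimensions are over $\E$, except where \eqref{eq:design} is invoked.

\subsection{Analysis of a Pass}

\begin{lemma}
\label{lem:pass}
Suppose a pass is run on a space $\mc U$. At its end, before any vector is discarded, the following hold.
\begin{enumerate}
\item The counters satisfy $\sum_rc_r=\sum_{i=1}^n\dim(\mc U\cap\mc J_i)$.
\item Every $\mb z\in\mc U$ that belongs to $\mc J_i$ for at least $\tau$ indices $i$ lies in $\mathrm{span}\{\mb z_r:c_r\ge\tau\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operations in (b) are invertible, so $\mb z_1,\ldots,\mb z_h$ always form a basis of $\mc U$. After (b), the nonzero rows $\mb z_r\mb H_i$ are linearly independent. Hence a combination $\sum_r\beta_r\mb z_r$ lies in $\mc J_i$ if and only if
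\begin{equation}
\beta_r=0\quad\text{for every $r$ with }\mb z_r\mb H_i\ne\mb 0.
\label{eq:support}
\end{equation}
In particular, exactly $\dim(\mc U\cap\mc J_i)$ counters are incremented at position $i$. This proves the first claim.

For the second claim, write $\mc C_g=\mathrm{span}\{\mb z_r:c_r\ge g\}$ for the current basis and counters. We prove by induction on $i$ that, after position $i$, a vector $\mb z\in\mc U$ that belongs to exactly $g$ of $\mc J_1,\ldots,\mc J_i$ lies in $\mc C_g$. For $i=0$ this holds because $\mc C_0=\mc U$.

Consider position $i$. After (a), each $\mc C_g$ is spanned by an initial segment of the basis. The operations in (b) preserve the span of every initial segment, so they change no $\mc C_g$. Step (c) can only enlarge these spaces. There are two cases.
\begin{itemize}
\item $\mb z\notin\mc J_i$. Then $\mb z\in\mc C_g$ before position $i$ by induction, and this remains true afterwards.
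\item $\mb z\in\mc J_i$. By induction, just before (c) the expansion $\mb z=\sum_r\beta_r\mb z_r$ involves only vectors with $c_r\ge g-1$. By \eqref{eq:support}, it involves only vectors whose counters are incremented in (c). Thus $\mb z\in\mc C_g$ after (c).
\end{itemize}
The claim follows by taking $i=n$, since $\mc C_g\subseteq\mc C_\tau$ for $g\ge\tau$.
\end{proof}

\subsection{Correctness}

\emph{No member of the list is lost in Step 2.} If $\mb u\in\mc L$, then by Property~\ref{prop:lift} its lift belongs to $\mc J_i$ for at least $\tau$ indices $i$. The lift lies in the initial space $\E^d$. By the second part of Lemma~\ref{lem:pass}, it stays in $\mc U$ after every pass. In particular, if $\mc U$ becomes $\{\mb 0\}$, then $\mc L$ is empty.

\emph{The final space is small.} Suppose that Step 2 ends with $\dim\mc U=h\ge1$. The last pass discarded nothing, so all of its $h$ counters reached $\tau$. The first part of Lemma~\ref{lem:pass} and Property~\ref{prop:banddesign} give
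\begin{equation}
\tau h\le\sum_{i=1}^n\dim(\mc U\cap\mc J_i)\le\kappa(h-1)+n.
\end{equation}
Therefore $(\tau-\kappa)h\le n-\kappa$, and since $h$ is an integer, $h\le L$.

\emph{The polynomial $P$ exists and vanishes on the labels of the list.} The $L+1$ linear forms $b_0,\ldots,b_L$ are linearly dependent on a space of dimension at most $L$. Hence \eqref{eq:relation} has a nonzero solution. For $\mb u\in\mc L$ we have $\hat{\mb u}\in\mc U$, so Property~\ref{prop:lift} gives
\begin{equation}
P(\mb u\mb a)=\sum_{j=0}^Lp_j\,b_j(\hat{\mb u})=0.
\end{equation}
Every member of $\mc L$ is thus a candidate. As $P$ is nonzero and has degree at most $L$, Property~\ref{prop:label} shows that there are at most $L$ candidates. In particular $|\mc L|\le L$, and $\mc L$ is empty if $P$ is constant.

\emph{Step 4 outputs exactly $\mc L$.} By \eqref{eq:Pi} and induction on $i$, the labels of two candidates end in the same factor if and only if the candidates agree at the same set of positions. The counter of that factor is the size of this set. So every output vector is in $\mc L$.

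Conversely, let $\mb u\in\mc L$. Its factor has counter at least $\tau$. Suppose this factor also had the label of a candidate $\mb u'\ne\mb u$ as a root. Then $\mb u-\mb u'\in\mc K_i$ for at least $\tau>\kappa$ indices $i$, which contradicts \eqref{eq:design} for the line spanned by $\mb u-\mb u'$. The factor is therefore linear, and $\mb u$ is output. Its entries are the coordinates of the root in the basis $1,\alpha,\ldots,\alpha^{m-1}$.

\subsection{Complexity}
\label{sec:complexity}

An operation in $\E$ costs $O(m^2)$ operations in $\F$, and $d=O(mL)$.

\emph{Preparation.} For each $i$, stack $\mb y_i$ on top of $\mb G_i$ and keep only a maximal linearly independent set of columns. This does not change the solutions $(b,\mb v)$ of $\mb v\mb G_i=b\mb y_i$, over $\F$ or over $\E$. It therefore changes none of $\mc K_i$, $\mc J_i$ and $\mc L$. The total cost is $O(nsm^2)$, and afterwards $\mb H_i$ has at most $(w+1)L\le2d$ columns.

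\emph{Steps 1--3.} One position of one pass costs $O(d^3)$ operations in $\E$. Every pass except the last lowers $\dim\mc U$, so there are at most $d+1$ passes. Step 3 solves one linear system of size at most $L\times(L+1)$. The total is $O(nd^4)$ operations in $\E$, which is $O(nm^6L^4)$ operations in $\F$.

\emph{Step 4.} We now explain how to compute \eqref{eq:Pi}. If $\theta=\sum_{e=0}^{m-1}\theta_e\alpha^e$ with $\theta_e\in\F$, then
\[
\theta^{q^j}=\sum_{e=0}^{m-1}\theta_e\,(\alpha^{q^j})^e,\qquad 0\le j<m.
\]
The matrix of this system is a Vandermonde matrix on the $m$ distinct conjugates of $\alpha$. Inverting it gives coefficients $\mu_{e,j}\in\E$, independent of $\theta$, with $\theta_e=\sum_j\mu_{e,j}\theta^{q^j}$. Define
\[
T_e(X)=\sum_{j=0}^{m-1}\mu_{e,j}X^{q^j}\bmod P(X),\qquad 0\le e<m.
\]
Then $T_e(\theta)=\theta_e$ for every root $\theta\in\E$ of $P$. Such a root is the label of a vector of $\F^w$ exactly when $\theta_e=0$ for all $e\ge w$. Since $X^{q^m}-X=\prod_{\theta\in\E}(X-\theta)$, it follows that
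\[
P_0=\gcd\left(P,\;(X^{q^m}-X)\bmod P,\;T_w,\ldots,T_{m-1}\right).
\]
Similarly, $P_i$ is the greatest common divisor of $P_0$ and the entries of the vector $(T_0,\ldots,T_{w-1})\mb G_i-\mb y_i$, of which there are at most $w+1$.

By repeated squaring, the conjugates of $\alpha$ and the residues $X^{q^j}\bmod P$ for $j\le m$ cost $O(mL^2\log q)$ operations in $\E$. The polynomials $T_e$ and $P_0$ then cost $O(m^3+m^2L+mL^2)$ operations in $\E$. For each $i$, computing $P_i$ and splitting the at most $L$ factors costs $O(m^2L+mL^2+L^3)$ operations in $\E$. Step 4 thus takes $O(nm^6L^4+m^3L^2\log q)$ operations in $\F$. This completes the proof of Theorem~\ref{thm:prune}.\hfill$\square$

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proofMain}

Set
\[
m=\left\lceil\frac2\eps\right\rceil,\qquad\kappa=\frac{k}{s-m+1},\qquad\tau=\lceil(R+\eps)n\rceil.
\]
If $\tau>n$, the list is empty, so assume $\tau\le n$. We have $m-1<2/\eps$, and hence $s-m+1\ge4/\eps^2$. In particular $m\le s$. Since $R\le1$,
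\[
\kappa=Rn\left(1+\frac{m-1}{s-m+1}\right)\le\left(R+\frac\eps2\right)n.
\]
It follows that
\begin{equation}
\tau-\kappa\ge\frac{\eps n}{2}\ge\frac nm,
\label{eq:gap}
\end{equation}
so \eqref{eq:tau} holds.

Run the algorithm of Lemma~\ref{lem:affine}. If it reports an empty list we are done, and if $w=0$ we test $f_0$ directly. Otherwise, let $\mb G_i$ be the matrix with rows $\pi_i(f_1),\ldots,\pi_i(f_w)$, and let $\mb y_i=\mb r_i-\pi_i(f_0)$. These are obtained by $w+1$ multipoint evaluations, in $\tilde O(mns)$ operations.

The map $\mb u\mapsto\sum_au_af_a$ is injective. It carries each subspace $\mc W\subseteq\F^w$ to a subspace of $\F[x]_{<k}$ of dimension less than $m$, and carries $\mc W\cap\mc K_i$ to the intersection of that subspace with $\ker\pi_i$. Lemma~\ref{lem:design} therefore gives \eqref{eq:design}, and we have an $(n,w,\kappa,\tau)_{\F}$-pruning instance. A vector $\mb u$ is in its list if and only if $f_0+\sum_au_af_a\in\mc L(\mb r,\tau)$.

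By \eqref{eq:L} and \eqref{eq:gap}, $L\le2/\eps$. Theorem~\ref{thm:prune} computes the list of the instance in
\[
O\!\left(\frac{ns}{\eps^2}+\frac{n}{\eps^{10}}+\frac{\log q}{\eps^5}\right)
\]
operations, and converting its members to polynomials costs $O(Lmk)=O(ns/\eps^2)$. Adding the cost $\tilde O(ns/\eps^3)$ of Lemma~\ref{lem:affine} gives \eqref{eq:cost}.\hfill$\square$

\section{Concluding Remarks}

We have shown that FRS codes can be list decoded up to capacity without randomness, at a cost that is near-linear in the length and polynomial in the inverse of the gap. The earlier decoders gave up either determinism or the polynomial dependence on the gap.

The pruning procedure uses only the subspace design inequality \eqref{eq:design}. It therefore applies to other codes with this property, such as univariate multiplicity codes \cite{GK16} and the constant-alphabet codes of \cite{GGH26}, whenever an affine space containing the list is available and its dimension is within the range of the design.

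Two questions remain. We have not tried to optimize the exponent of $1/\eps$ in \eqref{eq:cost}, and it would be useful to know how far it can be lowered. It is also natural to ask for an analogue for list recovery, where several symbols are proposed at each position. Lists can then be exponentially large in $1/\eps$ \cite{CZ25}, so the goal would be a deterministic decoder that is near-linear in $n$ and polynomial in the worst-case list size.

\appendices

\section{Proof of Lemma~\ref{lem:affine}}
\label{app:affine}

The argument follows \cite{GW13,GHKS24}, with the interpolation carried out as in \cite{BL94}.

\emph{Interpolation.} Index the entries of $\mb r_i$ by $0,\ldots,s-1$. Each pair $(i,j)$ with $i\in[n]$ and $0\le j\le s-m$ gives a point $\gamma^{(i-1)s+j}$ and a column vector $(1,\mb r_i[j],\ldots,\mb r_i[j+m-1])^t$. Enumerate these as $(x_l,\mb g_l)$ for $l=1,\ldots,N$, where $N=n(s-m+1)$. The points $x_l$ are distinct. We compute a nonzero vector $\mb Q=(Q_0,\ldots,Q_m)\in\F[x]^{m+1}$, with entries of degree at most $N/(m+1)$, such that
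\begin{equation}
\mb Q(x_l)\,\mb g_l=0\qquad(1\le l\le N).
\label{eq:interp}
\end{equation}

We maintain a nonsingular $(m+1)\times(m+1)$ polynomial matrix $\mb B$ whose rows satisfy the constraints treated so far, and integers $\delta_0,\ldots,\delta_m$ that bound the degrees of its rows. Initially $\mb B=\mb I$ and all $\delta_a=0$. To treat constraint $l$, compute the column $\mb e=\mb B(x_l)\mb g_l$. If $\mb e=\mb 0$, do nothing. Otherwise, among the rows with $e_a\ne0$ choose one with the least $\delta_a$. Subtract $e_{a'}/e_a$ times row $a$ from every other row $a'$. Then multiply row $a$ by $x-x_l$ and increase $\delta_a$ by one. These operations preserve nonsingularity, the degree bounds and the earlier constraints, and they enforce constraint $l$. At the end $\sum_a\delta_a\le N$, so a row with the least $\delta_a$ can be taken as $\mb Q$.

Each step multiplies $\mb B$ on the left by a matrix of degree at most one, which depends only on $x_l$, $\mb e$ and the $\delta_a$. The steps can therefore be organized recursively. Treat the first half of the constraints, obtaining the product $\mb B_1$ of their matrices and the updated $\delta_a$. In the second half, replace each $\mb g_l$ by $\mb B_1(x_l)\mb g_l$, using multipoint evaluation. Treat the second half to obtain $\mb B_2$, and return $\mb B_2\mb B_1$. A block of $N'$ constraints produces a matrix of degree at most $N'$, so the total cost is $\tilde O(m^3N)$.

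\emph{The functional equation.} For $f\in\mc L(\mb r,\tau)$, the polynomial
\begin{equation}
Q_0(x)+\sum_{j=1}^mQ_j(x)f(\gamma^{j-1}x)
\label{eq:functional}
\end{equation}
has degree less than $N/m+k$. By \eqref{eq:interp} and \eqref{eq:tau}, it has at least $\tau(s-m+1)\ge N/m+k$ distinct roots. Hence it is zero.

\emph{Solving the equation.} If $Q_1=\cdots=Q_m=0$, then $Q_0\ne0$ and the list is empty. Otherwise, take the largest power of $x$ that divides all of $Q_1,\ldots,Q_m$. If it does not divide $Q_0$, the list is again empty. If it does, divide $\mb Q$ by it. The polynomial $S(X)=\sum_{j=1}^mQ_j(0)X^{j-1}$ is now nonzero and has degree less than $m$.

Write $f=\sum_{l<k}\phi_lx^l$. The coefficient of $x^l$ in \eqref{eq:functional} equals $S(\gamma^l)\phi_l$ plus an affine function of $\phi_0,\ldots,\phi_{l-1}$. Call $l\in\{0,\ldots,k-1\}$ \emph{free} if $S(\gamma^l)=0$. These powers of $\gamma$ are distinct, so the number $w$ of free indices is less than $m$. Every choice of the free coefficients extends uniquely to an $f$ for which the coefficient of $x^l$ in \eqref{eq:functional} vanishes at all non-free $l<k$. The resulting polynomials form an affine space of dimension $w$ that contains the list.

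One such extension is computed recursively. To fill in an interval of indices, first fill in its lower half. Then add the contribution of that half to the equations of the upper half, which takes $m$ multiplications of polynomials truncated to the length of the interval. Finally fill in the upper half. This costs $\tilde O(mk)$ operations. Let $f_0$ be the extension of the zero vector, and let $f_0+f_a$ be the extension of the $a$-th unit vector. These $w+1$ computations give the required output within the stated complexity.\hfill$\square$

\section{Proof of Lemma~\ref{lem:design}}
\label{app:design}

This is the folded Wronskian argument of \cite{GK16}. Let $\mc W$ have dimension $h$, where $1\le h\le m$. Choose a basis $g_1,\ldots,g_h$ of monic polynomials of distinct degrees $d_1,\ldots,d_h$, and put
\[
\Delta(x)=\det\left[g_a(\gamma^jx)\right]_{1\le a\le h,\;0\le j<h}.
\]
The coefficient of $x^{d_1+\cdots+d_h}$ in $\Delta$ is the Vandermonde determinant of $\gamma^{d_1},\ldots,\gamma^{d_h}$. These elements are distinct because $d_a<k\le ns$. So $\Delta\ne0$, and $\deg\Delta\le h(k-1)$.

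Fix $i$ and let $h_i=\dim(\mc W\cap\ker\pi_i)$. A change of basis of $\mc W$ multiplies $\Delta$ by a nonzero constant. Use a basis whose first $h_i$ members lie in $\ker\pi_i$. The corresponding $h_i$ rows of the matrix vanish at $x=\gamma^{(i-1)s+l}$ for every $0\le l\le s-h$. Each of these $s-h+1$ points is therefore a root of $\Delta$ of multiplicity at least $h_i$. The points are distinct for distinct pairs $(i,l)$, so
\[
(s-h+1)\sum_{i=1}^nh_i\le h(k-1).
\]
The lemma follows since $h\le m$.\hfill$\square$

\end{document}
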